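\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tG}{\widetilde{\Gamma}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\title[Equivariant proper holomorphic maps]{Equivariant proper holomorphic maps among symmetric domains which are not of diagonal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
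\maketitle

\section{Introduction}

Write
$$
\Omega_{r,s}=\{Z\in M(r,s,\CC): I_r-ZZ^*>0\}
$$
for the bounded symmetric domain of type I, and $\BB^n=\Omega_{1,n}$ for the unit ball. The group $PU(r,s)$ acts on $\Omega_{r,s}$ by automorphisms. The letter $d$ denotes the Kobayashi distance.

\begin{definition}
Let $F:\BB^n\to\Omega_{r,s}$ be a holomorphic map.
\begin{enumerate}
\item The maps obtained by composing $F$ with automorphisms of the source and the target are called \emph{equivalent} to $F$.
\item $F$ is \emph{of diagonal type} if it is equivalent to a block diagonal map $\mathrm{diag}(z,h(z))$ or $\mathrm{diag}(z^T,h(z))$.
\item Given $\Gamma\subset\Aut(\BB^n)$ and a homomorphism $\rho:\Gamma\to PU(r,s)$, we call $F$ \emph{$\rho$-equivariant} if $F\circ\gamma=\rho(\gamma)\circ F$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{definition}

Seo \cite{Seo} constructed families of proper polynomial maps between domains of type I which have no block diagonal form. The purpose of this paper is to show that such families exist even under the requirement of equivariance for a cocompact lattice, with a source of dimension greater than one. They arise by deforming a totally geodesic embedding.

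\begin{thm}\label{main}
There is a cocompact lattice $\Gamma\subset\Aut(\BB^2)$ with the following property. For every small $t\in\CC\setminus\{0\}$ there are a homomorphism $\rho_t:\Gamma\to PU(7,11)$ and a $\rho_t$-equivariant holomorphic map $F_t:\BB^2\to\Omega_{7,11}$ such that:
\begin{enumerate}
\item $F_t$ is a proper holomorphic embedding, and
$$\tfrac13\, d(z,w)-2\le d(F_t(z),F_t(w))\le d(z,w).$$
\item $\rho_t$ is injective, and its image is discrete and Zariski dense.
\item $F_t(\BB^2)$ lies in no totally geodesic submanifold of positive codimension. In particular $F_t$ is not of diagonal type.
\item As $t\to0$, the maps $F_t$ converge locally uniformly to the totally geodesic embedding
$$
F_0(z)=\begin{pmatrix} z&0&0\\ 0&z^T&0\\ 0&0&0_{4\times 8}\end{pmatrix},
$$
and the second fundamental form of $F_t(\BB^2)$ tends to zero uniformly. The maps $F_t$ fall into infinitely many equivalence classes.
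\end{enumerate}
\end{thm}

The same holds for infinitely many targets $\Omega_{7,s}$; see Example \ref{more}.

For irreducible sources of rank at least $2$, properness alone forces total geodesy or a block diagonal form when the target has small rank \cite{Tsai,KZ,KMS}. For these sources, nonconstant maps equivariant for a cocompact lattice are totally geodesic whatever the target \cite{Mok}. For the disc there is no rigidity. The remaining irreducible sources are the balls $\BB^n$ with $n\ge2$.

For these balls the known general results point towards rigidity. The standard representation of a cocompact lattice is locally rigid, up to its centralizer, in $PU(m,1)$ \cite{GM,Cor} and in several other groups \cite{Kli}. Maximal representations into $SU(r,s)$ are standard \cite{KM}. Holomorphic immersions between compact ball quotients of dimensions $n$ and $m<2n$ are totally geodesic \cite{CM}, in partial answer to a question of Siu \cite{Siu}. It is conjectured that convex cocompact representations into $PU(m,1)$ always preserve a totally geodesic $\BB^n$. See \cite{Du,HP} for recent work on these two problems.

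Nonstandard equivariant maps $h$ do exist, for instance the fibrations of Livn\'e and the forgetful maps between ball quotients \cite{Liv,Der,DerM}. They give proper maps $\mathrm{diag}(z,h(z))$. To my knowledge, Theorem \ref{main} gives the first discrete, faithful and Zariski dense representations of a cocompact lattice of $PU(n,1)$, $n\geq2$, into a simple Lie group of higher rank. Thus superrigidity for these lattices fails even for discrete faithful representations; see \cite{Fis} for a discussion of this question.

\begin{cor}\label{gap}
There is a compact smooth ball quotient surface $X$ such that, for every $\varepsilon>0$, $X$ embeds holomorphically in a manifold $\Omega_{7,11}/\Lambda$ with $\Lambda$ discrete and Zariski dense. The embedding induces an isomorphism of fundamental groups. Its second fundamental form has norm less than $\varepsilon$ everywhere but is not identically zero.
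\end{cor}

This is a failure of gap rigidity in the sense of Eyssidieux and Mok \cite{EM}. Their counterexamples are varying curves in quotients of the bidisc, whereas here the surface is fixed and there is no product structure. The groups $\Lambda$ are not lattices, and the problems about ball targets are not settled here.

As in \cite{Seo}, the maps are built on an auxiliary space and then transferred. We start from equivariant holomorphic maps of the disc for a triangle group, which are flexible, and apply an Euler integral transform in two variables. This transform is a form of the middle convolution of Katz \cite{Katz} and of the Long--Moody construction \cite{Long}. It takes the trivial local system to the uniformization of a lattice of Deligne and Mostow \cite{DM,Mos}. The main point is to find six local systems whose transforms add up to $F_0$ and whose extension classes form an oriented cycle. The use of such cycles to produce stable objects is familiar from quiver representations \cite{King}. The estimate in (1) is an instance of the stability of Anosov representations \cite{GW}, and we prove it directly.

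Section 2 collects the results that we quote. Section 3 constructs the family on the line. Section 4 transfers it to the ball, proves Theorem \ref{main} and Corollary \ref{gap}, and gives further examples.

\section{Preliminaries}

\subsection{Variations of Hodge structure}
Give $\CC^{r+s}$ the standard Hermitian form of signature $(r,s)$. Sending $Z$ to the row space of $(I_r,Z)$ identifies $\Omega_{r,s}$ with the set of positive $r$-planes. Changing the sign of the form on the orthogonal complement of this plane defines a norm $|\cdot|_Z$ on $\CC^{r+s}$. We have $|gv|_{gZ}=|v|_Z$ for $g\in U(r,s)$, and
\begin{equation}\label{distance}
d(Z,Z')=\log\max_{v\ne0}\frac{|v|_{Z'}}{|v|_Z}.
\end{equation}
To check this formula, reduce to $Z=0$ and $Z'$ diagonal.

By a \emph{variation} we mean a polarized complex variation of Hodge structure. This is a flat bundle with a flat Hermitian form and a smooth orthogonal decomposition $\bigoplus_p H^p$. The form is positive on $H^p$ for odd $p$ and negative for even $p$. The subbundles $\bigoplus_{q\ge p}H^q$ are holomorphic and satisfy Griffiths transversality. We call $p$ the \emph{level}, and give $H^p$ its holomorphic structure as a graded quotient.

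When only the levels $1$ and $0$ occur, transversality is automatic. A variation with $\rank H^1=r$ and $\rank H^0=s$ is then the same as a representation into $U(r,s)$ together with an equivariant holomorphic map from the universal cover to $\Omega_{r,s}$, called the period map.

\begin{prop}[Deligne; {\cite[\S1]{Del}, \cite[\S2]{Zuc}}]\label{hodge}
\begin{enumerate}
\item For a variation on a projective manifold, the Hodge components of a flat global section are flat.
\item The local system of such a variation is semisimple. Each irreducible summand carries a variation, unique up to a shift of levels and a scaling of the form. The given variation is an orthogonal direct sum of such irreducible variations.
\item Let $U$ be a variation with levels $1,0$ on the total space of a smooth projective family of curves. Then the groups $H^1(C,U)$ of the fibers $C$ form a variation with levels $2,1,0$. Its part of level $2$ is $H^0(C,K\otimes H^1)$, and its part of level $0$ is $H^1(C,H^0)$.
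\end{enumerate}
\end{prop}

\begin{lem}\label{compact}
Let $\Pi$ be a cocompact lattice in $U(1,n)$ or $PU(1,n)$. Let $\rho_k:\Pi\to U(r,s)$ be representations with equivariant holomorphic maps $F_k:\BB^n\to\Omega_{r,s}$ such that $F_k(0)=0$. Then a subsequence of $(\rho_k,F_k)$ converges to a pair $(\rho_\infty,F_\infty)$ of the same kind. If the characters of the $\rho_k$ converge to the character of a semisimple representation $\rho$, then $\rho_\infty\cong\rho$.
\end{lem}
\begin{proof}
By the Schwarz lemma, $d(0,F_k(z))\le d(0,z)$. Hence the $F_k$ form a normal family of maps into $\Omega_{r,s}$, and $\rho_k(\gamma)$ is bounded for each $\gamma$. This gives the limit. By Proposition \ref{hodge}(2), $\rho_\infty$ is semisimple on a torsion-free subgroup of finite index, and hence on $\Pi$. It is therefore determined by its character.
\end{proof}

\subsection{Bundles on orbifold lines}
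Let $\tau$ be the coordinate on $\PP^1$. Let $P$ be $\PP^1$ with orbifold points of order $12$ at $0,1,\infty$. It is the quotient, by a finite group $G$, of the Fermat curve $C$ obtained by adjoining $\tau^{1/12}$ and $(\tau-1)^{1/12}$. Its orbifold fundamental group $\Delta$ is a cocompact Fuchsian group.

A bundle on $P$ is a $G$-equivariant bundle on $C$. Its sections, subsheaves and cohomology classes are the invariant ones, and its degree is the degree on $C$ divided by $|G|$. For distinct $x,y\in\CC\setminus\{0,1\}$, let $P_{x,y}$ be $P$ with two more orbifold points, of order $6$, at $x$ and $y$. We treat it in the same way, using the smooth curve $C_{x,y}$ obtained from $C$ by adjoining $((\tau-x)(\tau-y))^{1/6}$.

Let $\xi$ be a coordinate on $\PP^1$ centered at an orbifold point. A bundle $N$ has a local holomorphic frame $e_j$ on the covering curve such that the sections $\xi^{-s_j}e_j$ are invariant, with $0\le s_j<1$. We call the $s_j$ the \emph{weights}. They add modulo $1$ under tensor product. If $N$ is flat, its local monodromy is diagonalizable with eigenvalues $e^{2\pi i s_j}$. The Riemann--Roch theorem for the sheaf of invariant sections on $\PP^1$ gives
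\begin{equation}\label{RR}
\begin{split}
\chi(N)&=\deg N+\rank N-\sum_{s\ne0}(1-s),\\
\chi(K\otimes N)&=\deg N-\rank N+\sum s,
\end{split}
\end{equation}
where $s$ runs over all weights at all orbifold points. A line bundle with given weights and degree exists whenever $\deg N+\sum s\in\ZZ$. A line bundle with $\chi=0$ has no cohomology, since its sheaf of invariant sections is $\mathcal O(-1)$.

A \emph{graded Higgs bundle} will mean a bundle $H=H^1\oplus H^0$ with a holomorphic map $\theta:H^1\to K\otimes H^0$. If $\deg H=0$, it is \emph{stable} when every nonzero $\theta$-invariant subsheaf of smaller rank has negative degree. It is \emph{polystable} when it is a direct sum of stable ones of degree $0$.

\begin{prop}[{\cite{Sim1}, \cite[Theorem 7.18]{Sim2}}]\label{simpson}
A polystable graded Higgs bundle of degree $0$ on $P$ is the graded bundle of a variation. The monodromy representation of $\Delta$ has the same weights, and is irreducible if the Higgs bundle is stable. In a holomorphic family of polystable Higgs bundles, its character varies continuously.
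\end{prop}

The continuity theorem in \cite{Sim2} is stated for projective manifolds. To obtain the form above, apply it to $(C\times M)/G$, where $M$ is a simply connected projective manifold with a free action of $G$. This manifold has fundamental group $\Delta$.

\subsection{A Deligne--Mostow lattice}
Let $\cC$ be the space of unordered pairs $\{x,y\}$ of distinct points of $\CC\setminus\{0,1\}$. It is the complement in $\mathrm{Sym}^2\PP^1=\PP^2$ of three lines and a conic. The group $\pi_1(\cC)$ is generated by the conjugates of four meridians. These are the loops $m_0,m_1,m_\infty$ in which $x$ goes around $0,1,\infty$, and the half twist $\sigma$ which exchanges $x$ and $y$.

Let $\cL$ be the rank one local system, in the variables $\tau$ and $\{x,y\}$, spanned by the branches of
$$
\tau^{7/12}(\tau-1)^{7/12}\bigl((\tau-x)(\tau-y)\bigr)^{1/6}.
$$
Its weights at $0,1,\infty,x,y$ are $\mu=\frac1{12}(7,7,6,2,2)$. The groups $H^1(P_{x,y},\cL)$ form a variation $V$ on $\cC$, with ranks $1$ and $2$ in levels $1$ and $0$.

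The positive values of $1-\mu_i-\mu_j$ are $\frac14$ and $\frac13$, together with $\frac23$ for the pair $x,y$. No subset of the $\mu_i$ has sum $1$. Thus $\mu$ satisfies Mostow's half-integrality condition and the condition for cocompactness.

\begin{prop}[\cite{DM,Mos}]\label{mostow}
The projective monodromy group $\Gamma$ of $V$ is a cocompact lattice in $\Aut(\BB^2)$, and $\BB^2/\Gamma=\PP^2$. The quotient map is unramified over $\cC$, where its multivalued inverse is the period map of $V$. It is ramified to orders $4,4,3,3$ along the curves with meridians $m_0,m_1,m_\infty,\sigma$.
\end{prop}

Since $\BB^2$ is simply connected, the kernel of $\pi_1(\cC)\to\Gamma$ is normally generated by
\begin{equation}\label{relations}
m_0^4,\quad m_1^4,\quad m_\infty^3,\quad \sigma^3.
\end{equation}
We write $\tG\subset U(1,2)$ for the linear monodromy group of $V$.

\section{Variations of Hodge structure on the orbifold line}

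\subsection{Six stable Higgs bundles}
For a bundle $N$ on $P$, the weights of $N\otimes\cL$ at $0,1,\infty$ will be called the \emph{twisted weights} of $N$. Consider the following bundles. In the tables, all weights are multiplied by $12$, and semicolons separate the points $0,1,\infty$.
\begin{equation}\label{table}
\begin{array}{c|c|c|c|c|c}
 &\text{rank}&\text{degree}&\text{level}&\text{weights}&\text{twisted weights}\\ \hline
H_1&1&0&0&0;\ 0;\ 0&7;\ 7;\ 6\\
L^1&1&1/3&1&6;\ 6;\ 8&1;\ 1;\ 2\\
L^0&1&-1/3&0&5;\ 5;\ 6&0;\ 0;\ 0\\
H_3&2&0&1&5,9;\ 5,9;\ 0,8&0,4;\ 0,4;\ 6,2\\
H_4&2&0&0&0,5;\ 0,5;\ 6,8&7,0;\ 7,0;\ 0,2\\
H_5&1&0&0&6;\ 6;\ 0&1;\ 1;\ 6\\
H_6&1&0&0&9;\ 9;\ 6&4;\ 4;\ 0
\end{array}
\end{equation}
The five line bundles exist by the criterion following \eqref{RR}. The bundles $H_1,H_5,H_6$ are given by unitary characters of $\Delta$, and $H_1$ is trivial.

We take $H_3$ and $H_4$ to be irreducible unitary flat bundles, constructed as follows. If $a_1,a_2,a_3$ are the sides of a nondegenerate spherical triangle, there are noncommuting $B_j\in SU(2)$ with eigenvalues $e^{\pm ia_j}$ and $B_1B_2B_3=1$. Put $\zeta^c=e^{2\pi ic/12}$. For $H_3$, use the sides $(\frac\pi3,\frac\pi3,\frac\pi3)$ and the monodromies $\zeta^7B_1,\zeta^7B_2,\zeta^{10}B_3$. For $H_4$, use the sides $(\frac{5\pi}{12},\frac{5\pi}{12},\frac\pi6)$ and the monodromies $\zeta^{5/2}B_1,\zeta^{5/2}B_2,\zeta^{7}B_3$.

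The line bundle $\Hom(L^1,L^0)$ has degree $-\frac23$ and weights $\frac1{12}(11,11,10)$. Therefore $\chi(K\otimes\Hom(L^1,L^0))=1$, and there is a nonzero $\theta:L^1\to K\otimes L^0$. Put $H_2=(L^1\oplus L^0,\theta)$. It is stable, because every $\theta$-invariant subsheaf of rank one lies in $L^0$.

Give the other $H_j$ the zero Higgs field. Then $H_1,\dots,H_6$ are stable graded Higgs bundles of degree $0$. They are pairwise nonisomorphic, since their weights differ. Let $R_j$ be the representation of $\Delta$ which corresponds to $H_j$.

\begin{lem}\label{cycle}
The following six groups are nonzero:
\begin{gather*}
H^1(\Hom(H_1,L^0)),\quad H^1(\Hom(L^1,H_3)),\quad H^0(K\otimes\Hom(H_3,H_4)),\\
H^1(\Hom(H_4,H_5)),\quad H^1(\Hom(H_5,H_6)),\quad H^1(\Hom(H_6,H_1)).
\end{gather*}
\end{lem}
\begin{proof}
Formula \eqref{RR} gives the last column of the following table.
$$
\begin{array}{c|c|c|c}
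N&\deg N&\text{weights}&\\ \hline
\Hom(H_1,L^0)&-1/3&5;\ 5;\ 6&\chi(N)=-1\\
\Hom(L^1,H_3)&-2/3&3,11;\ 3,11;\ 0,4&\chi(N)=-1\\
\Hom(H_3,H_4)&0&0,3,7,8;\ 0,3,7,8;\ 0,6,8,10&\chi(K\otimes N)=1\\
\Hom(H_4,H_5)&0&1,6;\ 1,6;\ 4,6&\chi(N)=-2\\
\Hom(H_5,H_6)&0&3;\ 3;\ 6&\chi(N)=-1\\
\Hom(H_6,H_1)&0&3;\ 3;\ 6&\chi(N)=-1
\end{array}
$$
In each case the sign of the Euler characteristic proves the claim.
\end{proof}

\subsection{Deforming the direct sum}
For a graded Higgs bundle $H$ write $D''=\bar\partial+\theta$. Let $\mathcal A$ be the space of sums $\beta+\phi$, where $\beta$ is a $(0,1)$-form with values in $\End H^1\oplus\End H^0$, and $\phi$ is a $(1,0)$-form with values in $\Hom(H^1,H^0)$.

\begin{lem}\label{deform}
Let $H=H_1\oplus\dots\oplus H_m$ be a sum of stable graded Higgs bundles of degree $0$, pairwise nonisomorphic as ungraded Higgs bundles. Let $\alpha\in\mathcal A$ satisfy $D''\alpha=0$. Draw an arrow $i\to j$ when the component of $\alpha$ in $\Hom(H_i,H_j)$ is not $D''$-exact. Suppose that some arrow leaves each nonempty proper subset of $\{1,\dots,m\}$. Then there is a holomorphic family $H(t)$ of graded Higgs bundles such that $H(0)=H$ and $H(t)$ is stable for small $t\ne0$.
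\end{lem}
\begin{proof}
For $A\in\mathcal A$, the operator $D''+A$ defines a graded Higgs bundle exactly when
\begin{equation}\label{MC}
D''A+A\wedge A=0.
\end{equation}
This is an equation in the $(1,1)$-forms with values in $\Hom(H^1,H^0)$. By Serre duality, the cokernel of its linearization at $0$ is dual to the space of holomorphic maps $\psi:H^0\to H^1$ with $\theta\psi=0$ and $\psi\theta=0$. Such a $\psi$ is an endomorphism of the Higgs bundle $H$, so it acts on each $H_j$ by a scalar. Since it raises the level, it is zero.

The linearization is therefore onto. It remains onto if $\beta$ is restricted to a suitable finite dimensional space of smooth forms which contains the $(0,1)$-part of $\alpha$. Apply the implicit function theorem, with $\phi$ in a H\"older space. The small solutions of \eqref{MC} then form a finite dimensional complex manifold tangent to $\alpha$, and they are smooth by ellipticity. Choose a holomorphic arc $A_t=t\alpha+O(t^2)$ in this manifold. It defines $H(t)$.

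Suppose that $H(t_k)$ is not stable for a sequence of nonzero $t_k\to0$. Choose saturated invariant subsheaves $N_k$ of intermediate rank and nonnegative degree. Their degrees are bounded above. By properness of the relative Quot space, a subsequence converges to a $\theta$-invariant subsheaf $N\subset H$ of the same rank and degree. Since the $H_j$ are stable and pairwise nonisomorphic, $N=\bigoplus_{j\in J}H_j$ for a nonempty proper subset $J$.

In particular $N$ is a subbundle. So for large $k$, $N_k$ is the graph of a smooth map $\psi_k:N\to N'=\bigoplus_{j\notin J}H_j$, and $\psi_k\to0$ uniformly. Write $A_{t_k}$ in blocks with respect to $N\oplus N'$. The invariance of the graph under $D''+A_{t_k}$ reads
$$
D''\psi_k+A^{21}+A^{22}\psi_k-\psi_kA^{11}-\psi_kA^{12}\psi_k=0.
$$
Dividing by $t_k$ gives $D''(\psi_k/t_k)\to-\alpha^{21}$ in $L^2$. The operator $D''$ on sections has injective symbol, hence closed range. Thus $\alpha^{21}$ is exact. No arrow leaves $J$, which is a contradiction.
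\end{proof}

\begin{prop}\label{family}
For small $t\in\CC$ there are variations $U_t$ on $P$, with levels $1,0$ and Hodge bundles $H^1(t),H^0(t)$, such that:
\begin{enumerate}
\item $U_0=R_1\oplus\dots\oplus R_6$, and $U_t$ is irreducible for $t\ne0$.
\item The weights of $U_t$ are constant, and its character is continuous in $t$.
\item For a fixed pair $\{x,y\}$,
$$H^0(P_{x,y},K\otimes H^1(t)\otimes\cL)=0,\qquad \dim H^1(P_{x,y},H^0(t)\otimes\cL)=11.$$
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha$ be a sum of forms representing nonzero classes in the six groups of Lemma \ref{cycle}. None of these forms has source $L^0$ or target $L^1$. Their products with $\theta$ therefore vanish, and $D''\alpha=0$.

The five $(0,1)$-forms are not $\bar\partial$-exact, so they are not $D''$-exact. The holomorphic $(1,0)$-form is not $D''$-exact because $H_3$ and $H_4$ have zero Higgs field. We obtain the oriented cycle
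$$1\to2\to3\to4\to5\to6\to1.$$
Lemma \ref{deform} and Proposition \ref{simpson} give (1) and (2).

We check (3) first at $t=0$. Recall that $\cL$ has weight $\frac16$ at $x$ and at $y$. For $j\ne2$, the bundle $H_j\otimes\cL$ is unitary and flat, and its monodromy around $x$ fixes no nonzero vector. So neither it nor its dual has a nonzero section.

By \eqref{RR}, both $K\otimes L^1\otimes\cL$ and $K\otimes H_3\otimes\cL$ have Euler characteristic $0$. The first is a line bundle. The second has $H^1=0$ by Serre duality. Hence neither has a nonzero section.

For $N=H_1,L^0,H_4,H_5,H_6$, formula \eqref{RR} gives
$$\chi(N\otimes\cL)=-2,\ -1,\ -3,\ -3,\ -2.$$
None of these five bundles $N\otimes\cL$ has a nonzero section, so $h^1=11$ for their sum. For small $t$, the vanishing of $H^0$ persists by semicontinuity, and the Euler characteristics do not change. This proves (3).
\end{proof}

\section{Equivariant proper holomorphic maps into domains of type I}

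\subsection{Construction of maps from $\BB^2$ to $\Omega_{r,s}$}
For a representation $U$ of $\Delta$, the groups
$$E(U)_{\{x,y\}}=H^1(P_{x,y},U\otimes\cL)$$
form a local system $E(U)$ on $\cC$. The fiber is also $H^1(\PP^1,j_*(U\otimes\cL))$, where $j$ is the inclusion of the complement of the five points. The transform $E$ preserves direct sums, and $E(R_1)=V$.

The monodromy at $x$ forces $H^0=H^2=0$. Computing the Euler characteristic, we find that the rank of $E(U)$ is the number of nonzero twisted weights of $U$. For $R_1,\dots,R_6$ these numbers are
\begin{equation}\label{ranks}
3,\ 3,\ 4,\ 3,\ 3,\ 2,\qquad\text{with sum }18.
\end{equation}

\begin{definition}
$U$ is \emph{admissible} if its twisted weights lie in $\frac1{12}\{0,1,4,7\}$ at $0$ and $1$, and in $\frac1{12}\{0,2,6\}$ at $\infty$.
\end{definition}

By \eqref{table}, all $R_j$ and all $U_t$ are admissible. Put $\omega=e^{2\pi i/3}$ and $\lambda=e^{-\pi i/3}$.

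\begin{lem}\label{local}
Let $U$ be admissible. Then $m_0$, $m_1$, $\lambda^{-1}m_\infty$ and $\sigma$ are diagonalizable on $E(U)$. Each of the first three has one eigenvalue $e^{2\pi i(a+1/6)}$ for every nonzero twisted weight $a$ at the corresponding point. The operator $\sigma$ has the eigenvalue $\omega^{-1}$ with multiplicity $\rank U$. All other eigenvalues are $1$.
\end{lem}
\begin{proof}
Let $x$ turn around $0$ inside a disc $D$ which avoids $1,\infty,y$. The monodromy of $U\otimes\cL$ along $\partial D$ has eigenvalues $e^{2\pi i(a+1/6)}$, and none of these is $1$. By Mayer--Vietoris, $E(U)_{\{x,y\}}$ is the direct sum of the cohomology of $D$ and that of its complement. The loop acts trivially on the second summand.

On $D$, the local system is a sum of rank one systems spanned by $\tau^a(\tau-x)^{1/6}$. Such a summand contributes nothing if $a=0$. If $a\ne0$, it contributes a line, spanned by the class of $\tau^{-a}(\tau-x)^{-1/6}d\tau$. The period of this form between $0$ and $x$ is a nonzero multiple of $x^{1-a-1/6}$. Hence a flat section of this line has monodromy $e^{2\pi i(a+1/6)}$.

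The same argument applies to $m_1$. For $m_\infty$ use $\tau'=1/\tau$ and $x'=1/x$. The identity $\tau-x=(x'-\tau')/(\tau'x')$ reduces us to the preceding case, with an extra factor $x'^{-1/6}$ whose monodromy is $\lambda$.

For $\sigma$, take a disc containing only $x$ and $y$. Its boundary monodromy is $\omega\ne1$. On it, the local system is a sum of $\rank U$ copies of the system spanned by $((\tau-x)(\tau-y))^{1/6}$. The corresponding period is a nonzero multiple of $(x-y)^{2/3}$, which gives the eigenvalue $\omega^{-1}$.
\end{proof}

It follows that the four elements \eqref{relations} act on $E(U)$ by the scalars $1,1,-1,1$, for every admissible $U$. This applies in particular to $V$. Hence $\tG$ is an extension of $\Gamma$ by $\{\pm1\}$, and it is a cocompact lattice in $U(1,2)$. Moreover $E(U)$ is a representation of $\tG$, and its projectivization is a representation of $\Gamma$.

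\begin{prop}\label{transform}
Let $U$ be admissible.
\begin{enumerate}
\item If $U$ is irreducible and has a nonzero twisted weight at $0$, then $E(U)$ is irreducible, even on a curve $y=\mathrm{const}$.
\item If representations with the same weights as $U$ converge to $U$, then the characters of their transforms converge to the character of $E(U)$.
\item Suppose that $U$ is a variation with Hodge bundles $H^1,H^0$, and that $H^0(P_{x,y},K\otimes H^1\otimes\cL)=0$ for one pair $\{x,y\}$. Put
$$s=\dim H^1(P_{x,y},H^0\otimes\cL),\qquad r=\rank E(U)-s.$$
Then $E(U)$ takes values in $U(r,s)$ and admits an equivariant holomorphic map $\BB^2\to\Omega_{r,s}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Fix $y$. As a local system in $x$, $E(U)$ is the middle convolution of
$$U\otimes\tau^{7/12}(\tau-1)^{7/12}(\tau-y)^{1/6}$$
with the kernel $(\tau-x)^{1/6}$. Middle convolution preserves irreducibility for local systems with nontrivial monodromy at two or more finite points \cite[\S2.9]{Katz}. Here $0$ and $y$ are two such points.

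(2) The fiber of $E(U)$ is the first cohomology of the orbifold fundamental group of $P_{x,y}$. The cocycles and coboundaries are the kernel and the image of linear maps which depend continuously on $U$. Their dimensions are constant, because $H^0=0$ and $\dim H^1$ depends only on the weights. So both spaces vary continuously. An element of $\pi_1(\cC)$ acts on cocycles through a lift to the orbifold fundamental group of the total space of the family $P_{x,y}$. This action is also continuous in $U$.

(3) The local system $\cL$ becomes trivial on the smooth family of curves $C_{x,y}$. Apply Proposition \ref{hodge}(3) to this family, and take invariants under the covering group. Then $E(U)$ is a variation on $\cC$. Its part of level $2$ is zero, and its part of level $0$ has rank $s$.

Since $E(U)$ factors through $\tG$, its period map is single valued and equivariant on the preimage of $\cC$ in $\BB^2$. It is bounded, so it extends holomorphically to $\BB^2$. By the maximum principle for the operator norm, the extension still takes values in $\Omega_{r,s}$.
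\end{proof}

\begin{lem}\label{center}
As a representation of $\tG$,
$$E(U_0)\cong V\oplus(V^*\otimes\psi)\oplus W,$$
where $\psi$ is a character of finite order and $W$ is unitary of rank $12$.
\end{lem}
\begin{proof}
For $3\le j\le6$, the twisted weights of $H_j$ have sum $\frac23\rank H_j$. So $\chi(K\otimes H_j\otimes\cL)=0$. As in the proof of Proposition \ref{family}, this bundle has no cohomology. Regard $R_j$ as a variation concentrated in level $1$. Then Proposition \ref{transform}(3), with $s=0$, shows that $E(R_j)$ is unitary.

It remains to identify $E(R_2)$. On a curve $y=\mathrm{const}$, Lemma \ref{local} gives the following eigenvalues of the local monodromies.
$$
\begin{array}{c|c|c|c}
&x=0\text{ or }1&x=y&x=\infty\\ \hline
V&1,1,-i&1,1,\omega&\lambda,\lambda,\lambda\omega^2\\
E(R_2)&1,1,i&1,\omega,\omega&\lambda,\lambda,\lambda\omega
\end{array}
$$
Tensor $V^*$ with the character which takes the values $1,1,\omega,\omega^{-1}$ at $0,1,y,\infty$. Since $\omega^{-1}=\lambda^2$, the result has the same local monodromies as $E(R_2)$. Both systems are irreducible by Proposition \ref{transform}(1). Their index of rigidity is $-2\cdot3^2+4\cdot5=2$. By \cite[Theorem 1.1.2]{Katz} they are isomorphic on this curve.

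The fundamental group of the curve is normal in the fundamental group of the space of ordered pairs $(x,y)$. By Schur's lemma, $E(R_2)$ and $V^*$ differ on the latter group by a character $\psi$. This group maps onto $\tG$, because it contains $\sigma^2$ and $\sigma$ has order $3$ in $\tG$. Finally, $\psi$ has finite order because $\tG$ is generated by conjugates of four elements of finite order.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{family}, Proposition \ref{transform} and \eqref{ranks}, $E(U_t)$ is a representation $\tG\to U(7,11)$, irreducible for $t\ne0$. It has an equivariant holomorphic map $F_t:\BB^2\to\Omega_{7,11}$. We write $\rho_t$ both for this representation and for its projectivization. After conjugating, we may assume $F_t(0)=0$.

\medskip
\emph{Convergence.}
Let $t_k\to0$. Apply Lemma \ref{compact} to $\Delta$ and the variations $U_{t_k}$. After conjugating and passing to a subsequence, the $U_{t_k}$ converge to a representation isomorphic to $U_0$. By Proposition \ref{transform}(2), the characters of $\rho_{t_k}$ converge to that of $E(U_0)$.

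Now apply Lemma \ref{compact} to $\tG$. A further subsequence of $F_{t_k}$ converges to the period map $F_\infty$ of a variation whose local system is $V\oplus(V^*\otimes\psi)\oplus W$. Use Proposition \ref{hodge}(2) on a smooth finite cover of $\BB^2/\Gamma$. The variations on $V$ and $V^*\otimes\psi$ each occupy two levels, and only two levels are available, so neither can be shifted. Up to automorphisms, their period maps are $z\in\Omega_{1,2}$ and $z^T\in\Omega_{2,1}$, by Proposition \ref{mostow} and duality. Each irreducible summand of $W$ occupies one level, so $W$ contributes a constant point of $\Omega_{4,8}$.

Thus $F_\infty$ differs from $F_0$ by an automorphism of $\Omega_{7,11}$ fixing $0$. Since the sequence $t_k$ was arbitrary, we can compose each $F_t$ with such an automorphism so that $F_t\to F_0$ locally uniformly as $t\to0$.

\medskip
\emph{Proof of (1).}
Choose a compact set $D\subset\BB^2$ with $\Gamma D=\BB^2$. For a unit speed geodesic $c$ in $\BB^2$ and a vector $v\in\CC^{18}$, put
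$$n_t(u)=|v|^2_{F_t(c(u))}.$$
The map $F_0$ is equivariant for the whole group $SU(1,2)$, acting by the sum of the standard representation, its dual and a trivial representation. The generator of the translations along $c$ is self-adjoint for the norm at $F_0(c(0))$, with eigenvalues $1,0,-1$. Hence
$$n_0(u)=a_+e^{2u}+a_0+a_-e^{-2u},\qquad a_+,a_0,a_-\ge0,$$
and therefore
$$
n_0(2)-4n_0(1)+4n_0(0)=a_+(e^2-2)^2+a_0+a_-(2-e^{-2})^2\ge n_0(0).
$$
Also, $n_0(1)=e^2n_0(0)$ for a suitable $v\ne0$.

By locally uniform convergence, the following hold for all small $t$ and all $c$ with $c(0)\in D$:
\begin{align}
n_t(2)-2n_t(1)&\ge2\bigl(n_t(1)-2n_t(0)\bigr)&&\text{for every }v,\label{cone}\\
n_t(1)&>2n_t(0)&&\text{for some }v.\label{start}
\end{align}
By the equivariance of $F_t$, they hold for every geodesic $c$. Start with $v$ as in \eqref{start}, and apply \eqref{cone} to the successive unit shifts of $c$. This gives $n_t(k)\ge2^kn_t(0)$ for all integers $k\ge0$. By \eqref{distance},
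$$d\bigl(F_t(c(0)),F_t(c(k))\bigr)\ge\tfrac k2\log2\ge\tfrac k3.$$
Since $F_t$ does not increase $d$, both inequalities in (1) follow. In particular $F_t$ is proper.

If $F_t(z)=F_t(w)$, then $d(z,w)\le6$, and by equivariance we may assume $z\in D$. On the compact $6$-neighborhood of $D$, the maps $F_t$ converge with all derivatives to the embedding $F_0$. So $F_t$ is injective and immersive for small $t$. This proves (1).

\medskip
\emph{Proof of (2).}
The homomorphism $\rho_t:\Gamma\to PU(7,11)$ is injective because $F_t$ is injective. Its image is discrete because $F_t$ is proper.

Let $t\ne0$. Choose a torsion-free normal subgroup $\Gamma'\subset\tG$ of finite index such that the Zariski closure $\mathbf G$ of $\rho_t(\Gamma')$ in $GL(18,\CC)$ is connected. By Clifford's theorem, $\rho_t|_{\Gamma'}$ is a sum of $\ell$ irreducible representations, all conjugate under $\tG$.

The group $\tG$ acts holomorphically on $\BB^2/\Gamma'$. By Proposition \ref{hodge}(2), the variations on the $\ell$ summands therefore have the same Hodge numbers, up to a shift. If each occupied a single level, $F_t$ would be constant. Hence each occupies both levels, with the same ranks. It follows that $\ell$ divides both $7$ and $11$. So $\ell=1$, and $\mathbf G$ is irreducible and hence reductive.

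For $a\in\CC^*$, let $h(a)$ act by $a$ on the $7$-plane $F_t(0)$ and by $1$ on its orthogonal complement. By Proposition \ref{hodge}(1), $h(a)$ preserves the space of $\mathbf G$-invariant tensors of each type. A reductive group is the stabilizer of its invariant tensors, so $h(a)$ normalizes $\mathbf G$.

We now use a result of Serre \cite[Proposition 5]{Ser}. A connected irreducible algebraic subgroup of $GL(N,\CC)$ which contains the scalars and a one-parameter subgroup $\mathrm{diag}(aI_r,I_s)$, with $r+s=N$ and $r,s$ coprime, equals $GL(N,\CC)$. Thus $\mathbf G$, $h(\CC^*)$ and the scalars generate $GL(18,\CC)$. Consequently $\mathbf G$ is normal in $GL(18,\CC)$. Being irreducible, it contains $SL(18,\CC)$. This proves (2).

\medskip
\emph{Proof of (3) and (4).}
Let $M$ be the smallest complete totally geodesic submanifold containing $F_t(\BB^2)$. It is invariant under $\rho_t(\Gamma)$. So $\rho_t(\Gamma)$ normalizes the nonzero Lie subalgebra of $\mathfrak{su}(7,11)$ generated by the infinitesimal transvections along $M$. By (2) this subalgebra is an ideal, and hence it is all of $\mathfrak{su}(7,11)$. Therefore $M=\Omega_{7,11}$. Block diagonal matrices form a totally geodesic submanifold, so (3) follows.

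The norm of the second fundamental form of $F_t$, for the Bergman metric of the target, is a $\Gamma$-invariant function on $\BB^2$. On $D$ it tends to zero uniformly, because $F_0$ is totally geodesic. Its supremum depends only on the equivalence class of $F_t$, and it is positive for $t\ne0$ by (3). Hence infinitely many classes occur. This completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{gap}]
Fix a torsion-free subgroup $\Gamma_1\subset\Gamma$ of finite index. Put $X=\BB^2/\Gamma_1$ and $\Lambda=\rho_t(\Gamma_1)$, with $t\ne0$ small. Then $\Lambda\cong\Gamma_1$ is torsion-free, discrete and Zariski dense. If $F_t(z)=\rho_t(\gamma)F_t(w)$, then $z=\gamma w$, because $F_t$ is injective. So $F_t$ induces an embedding $X\to\Omega_{7,11}/\Lambda$. The assertion about its second fundamental form follows from parts (3) and (4) of Theorem \ref{main}.
\end{proof}

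\subsection{Further examples}
\begin{example}\label{more}
Theorem \ref{main} holds, with the same lattice $\Gamma$, for the targets $\Omega_{7,\,11+8k}$ with $k\ge0$ and $k\not\equiv3\pmod 7$. The zero block of $F_0$ then has size $4\times(8+8k)$.

The bundle $\Hom(H_6,H_4)$ has weights $\frac1{12}(3,8;\,3,8;\,0,2)$, so its Euler characteristic is $-1$. This gives a cycle $4\to5\to6\to4$ inside level $0$. By Lemma \ref{deform}, $H_4\oplus H_5\oplus H_6$ deforms to stable bundles $N$ of rank $4$. These correspond to irreducible unitary representations whose characters approach a reducible one. So they include infinitely many isomorphism classes. Choose $k$ pairwise nonisomorphic ones and add them, in level $0$, to $H_1\oplus\dots\oplus H_6$.

Computing summand by summand with \eqref{RR} gives
$$\chi(\Hom(H_4,N))=1-2+0=-1,\qquad\chi(\Hom(N,H_1))=0+0-1=-1.$$
So we may add arrows from $H_4$ to each $N$ and from each $N$ to $H_1$, and Lemma \ref{deform} applies again.

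As in Lemma \ref{center}, the transform of each $N$ is unitary of rank $8$. Each adds $8$ to the dimension in Proposition \ref{family}(3). The proof of Theorem \ref{main} now applies without change, since $7$ and $11+8k$ are coprime.
\end{example}

\begin{thebibliography}{99}

\bibitem{CM} H.-D. Cao and N. Mok, \emph{Holomorphic immersions between compact hyperbolic space forms}, Invent. Math. 100 (1990), 49--61.

\bibitem{Cor} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988), 361--382.

\bibitem{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem{Der} M. Deraux, \emph{Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata 150 (2011), 377--389.

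\bibitem{DerM} B. Deroin and J. March\'e, \emph{Toledo invariants of topological quantum field theories}, arXiv:2207.09952.

\bibitem{Du} R. Du, \emph{Split normal bundles and rigidity of holomorphic immersions from compact ball quotients}, arXiv:2610.24374.

\bibitem{EM} P. Eyssidieux and N. Mok, \emph{On the validity or failure of gap rigidity for certain pairs of bounded symmetric domains}, Asian J. Math. 8 (2004), 773--794.

\bibitem{Fis} D. Fisher, \emph{Superrigidity, arithmeticity, normal subgroups: results, ramifications and directions}, in: Dynamics, geometry, number theory, Univ. Chicago Press, 2022.

\bibitem{GM} W. M. Goldman and J. J. Millson, \emph{Local rigidity of discrete groups acting on complex hyperbolic space}, Invent. Math. 88 (1987), 495--520.

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

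\bibitem{HP} K. Huang, J. Park, A. Skenderi, J. A. Srimurthy, R. Wen and A. Zimmer, \emph{Rigidity of proper holomorphic maps between balls with H\"older boundary regularity}, arXiv:2602.05795.

\bibitem{Katz} N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton Univ. Press, 1996.

\bibitem{KMS} S.-Y. Kim, N. Mok and A. Seo, \emph{Proper holomorphic maps between bounded symmetric domains with small rank differences}, arXiv:2307.03390.

\bibitem{KZ} S.-Y. Kim and D. Zaitsev, \emph{Rigidity of proper holomorphic maps between bounded symmetric domains}, Math. Ann. 362 (2015), 639--677.

\bibitem{King} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994), 515--530.

\bibitem{Kli} B. Klingler, \emph{Local rigidity for complex hyperbolic lattices and Hodge theory}, Invent. Math. 184 (2011), 455--498.

\bibitem{KM} V. Koziarz and J. Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. 185 (2017), 493--540.

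\bibitem{Liv} R. Livn\'e, \emph{On certain covers of the universal elliptic curve}, Ph.D. thesis, Harvard University, 1981.

\bibitem{Long} D. D. Long, \emph{Constructing representations of braid groups}, Comm. Anal. Geom. 2 (1994), 217--238.

\bibitem{Mok} N. Mok, \emph{Metric rigidity theorems on Hermitian locally symmetric manifolds}, World Scientific, 1989.

\bibitem{Mos} G. D. Mostow, \emph{Generalized Picard lattices arising from half-integral conditions}, Publ. Math. IH\'ES 63 (1986), 91--106.

\bibitem{Seo} A. Seo, \emph{New examples of proper holomorphic maps among symmetric domains}, Michigan Math. J. 64 (2015), 435--448.

\bibitem{Ser} J.-P. Serre, \emph{Sur les groupes de Galois attach\'es aux groupes $p$-divisibles}, in: Proceedings of a conference on local fields, Springer, 1967, 118--131.

\bibitem{Sim1} C. T. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988), 867--918.

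\bibitem{Sim2} C. T. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994), 5--79.

\bibitem{Siu} Y.-T. Siu, \emph{Some recent results in complex manifold theory related to vanishing theorems for the semipositive case}, in: Arbeitstagung Bonn 1984, Lecture Notes in Math. 1111, Springer, 1985, 169--192.

\bibitem{Tsai} I-H. Tsai, \emph{Rigidity of proper holomorphic maps between symmetric domains}, J. Differential Geom. 37 (1993), 123--160.

\bibitem{Zuc} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979), 415--476.

\end{thebibliography}

\end{document}
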